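\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\def\C{{\mathbb{C}}}
\def\R{{\mathbb{R}}}
\def\hh{{\mathcal H}}
\def\LL{{\mathcal L}}
\def\eps{\varepsilon}
\def\ffi{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\norm}[1]{{\left\|{#1}\right\|}}
\newcommand{\scal}[1]{{\left\langle{#1}\right\rangle}}
\newcommand{\step}[2]{\vskip4pt\noindent{\it #1 step.} {\sl #2}\vskip3pt}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}

\begin{document}

\title[The endpoint of Hardy's uncertainty principle]{Heat kernels and the
endpoint of Hardy's uncertainty principle for time-independent potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $L^2$ form of Hardy's uncertainty principle holds at the
critical rate for the Schr\"odinger equation with any bounded time-independent
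potential, real or complex, in any dimension. This answers a question of
Escauriaza, Kenig, Ponce and Vega, who showed that the statement fails when
the potential may depend on time. We also find all solutions which have the
critical decay up to a polynomial factor. They are the analogues of Hermite
functions, and they form a space whose dimension does not depend on the
potential. In particular, the extremals of Hardy's theorem are the multiples
of the heat kernel taken at a complex time.
\end{abstract}

\keywords{Uncertainty principles; Schr\"odinger equation; Hermite functions;
heat kernel; logarithmic convexity}
\subjclass{35B60; 35Q41; 42B10}
\maketitle

\section{Introduction and Notations.}

A quantum particle cannot be tightly confined at two different instants. To
put this in quantitative terms, let $d\geq1$ and $T>0$, and let
$u\in C([0,T];L^2(\R^d))$ solve
\begin{equation}\label{schr}
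i\partial_tu=-\Delta u+Vu .
\end{equation}
When $V=0$, one passes from $u(0)$ to $u(T)$ by a Fourier transform, a dilation
and two unimodular factors. The theorems of Hardy \cite{Ha} and of Cowling and
Price \cite{CP} then take the following form.

\medskip
{\bf Hardy's uncertainty principle.} Let $V=0$ and $\alpha,\beta>0$. If
\begin{equation}\label{hardy}
e^{|x|^2/\beta^2}u(0)\in L^2(\R^d)\quad\text{and}\quad
e^{|x|^2/\alpha^2}u(T)\in L^2(\R^d)
\end{equation}
with $\alpha\beta\leq4T$, then $u=0$. If $\alpha\beta=4T$ and these two
functions are only assumed to be bounded, then $u(0)$ is a multiple of
$\exp\bigl(-(\beta^{-2}+\frac{i}{4T})|x|^2\bigr)$.
\medskip

The surveys \cite{EKPV12} and \cite{FM} describe the many extensions of this
principle. The closest to ours is due to Escauriaza, Kenig, Ponce and Vega
\cite{EKPV10}, who improved their earlier result \cite{EKPV08} and showed that
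\eqref{hardy} implies $u=0$ when $\alpha\beta<4T$. Their potential is bounded.
It is either real and time-independent, up to a term with Gaussian decay, or
small at infinity in the norm of $L^1_tL^\infty_x$. They also showed that the
endpoint $\alpha\beta=4T$ fails for a complex potential which depends on time.
Endpoint counterexamples with real coefficients were then given by Cassano and
Fanelli \cite{CF} with a magnetic potential, and by Fu and Sun \cite{FS} with
a scalar potential $V(x,t)$ on the line.

In \cite[Section 2]{EKPV12}, the authors ask whether there is an endpoint
counterexample with a time-independent potential. We show that there is none.

\begin{theorem}[Endpoint uniqueness]\label{thend}
Let $V\in L^\infty(\R^d;\C)$ be independent of time. If a solution of
\eqref{schr} satisfies \eqref{hardy} with $\alpha\beta\leq4T$, then $u=0$.
\end{theorem}

No decay, smallness or regularity is asked of $V$. For complex potentials
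without decay, even the case $\alpha\beta<4T$ is not covered by \cite{EKPV10}.
Some restriction on the growth of $V$ is needed, as the ground state
$e^{-\lambda|x|^2/2}$ for $V=\lambda^2|x|^2$ shows when $\lambda$ is large.

For the Fourier transform, Bonami, Demange and Jaming \cite{BDJ} showed that
allowing a polynomial loss in such conditions turns the uniqueness theorem
into a characterization of Hermite functions. We prove the corresponding
statement for every $V$, and Theorem \ref{thend} will be a special case.

From now on $V\in L^\infty(\R^d;\C)$, $M=\norm V_\infty$ and $H=-\Delta+V$, so
that $u(t)=e^{-itH}u(0)$. We write $\norm{\cdot}$ and $\scal{\cdot,\cdot}$ for
the norm and the inner product of $L^2=L^2(\R^d)$, and
$$
\norm g_b=\bigl\|e^{b|x|^2/4}g\bigr\|,\qquad a(z)=\Re\frac1z,\qquad
G_z(x)=(4\pi z)^{-d/2}e^{-|x|^2/4z}.
$$
The space with norm $\norm\cdot_b$ is called $L^2_b$. A \emph{solution on the
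half-plane} $\Pi_\sigma=\{\Re\tau>\sigma\}$ is a holomorphic map
$U:\Pi_\sigma\to L^2$ such that $U(\tau+z)=e^{-zH}U(\tau)$ whenever
$\Re z\geq0$. For an integer $m\geq0$, let $\hh_m(V)$ be the space of
solutions on $\Pi_0$ such that
$$
\bigl\|e^{|x|^2/8s}U(s)\bigr\|=O\bigl(s^{-\frac m2-\frac d4}\bigr)
\qquad\text{as }s\to0^+ .
$$
The space $\hh_0(V)$ is spanned by the heat kernel $k_\tau=e^{-\tau H}\delta_0$.
The space $\hh_m(0)$ is spanned by the Hermite functions
$\partial_x^\gamma G_\tau$ with $|\gamma|\leq m$. Finally, when
$\alpha\beta=4T$, we set
\begin{equation}\label{tau}
\tau_1=\frac{T\beta}{\alpha+i\beta},\qquad
\tau_2=\tau_1+iT=\frac{i\alpha}{\beta}\,\tau_1 .
\end{equation}
Then $a(\tau_1)=4/\beta^2$ and $a(\tau_2)=4/\alpha^2$, and the segment
$[\tau_1,\tau_2]$ is seen from the origin under a right angle.

\begin{theorem}[Hermite type]\label{thmain}
Let $\alpha\beta=4T$ and $N\geq0$. A non zero solution of \eqref{schr}
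satisfies
\begin{equation}\label{hyp}
\frac{e^{|x|^2/\beta^2}}{(1+|x|)^N}\,u(0)\in L^2\quad\text{and}\quad
\frac{e^{|x|^2/\alpha^2}}{(1+|x|)^N}\,u(T)\in L^2
\end{equation}
if and only if $u(t)=U(\tau_1+it)$, with $U\in\hh_m(V)$ for some integer
$0\leq m<N-\frac d2$. Moreover $\dim\hh_m(V)=\binom{m+d}{d}$ for every $V$.
\end{theorem}

Thus \eqref{hyp} forces $u=0$ exactly when $N\leq d/2$. This gives Theorem
\ref{thend}, since increasing $\alpha$ weakens \eqref{hardy}. We also recover
the three cases of Hardy's original theorem, including the case of equality.

\begin{theorem}[Hardy type]\label{thhardy}
Consider the solutions of \eqref{schr} for which $e^{|x|^2/\beta^2}u(0)$ and
$e^{|x|^2/\alpha^2}u(T)$ are bounded.
\begin{enumerate}
\item If $\alpha\beta<4T$, the only one is $u=0$.
\item If $\alpha\beta=4T$, they are exactly the multiples of
$t\mapsto k_{\tau_1+it}$.
\item If $\alpha\beta>4T$, their initial data are dense in $L^2$.
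\end{enumerate}
\end{theorem}

\begin{theorem}[Cowling--Price type]\label{thcp}
Let $\alpha\beta=4T$ and $1\leq p,q\leq\infty$, with $\min(p,q)<\infty$. If a
solution of \eqref{schr} satisfies $e^{|x|^2/\beta^2}u(0)\in L^p$ and
$e^{|x|^2/\alpha^2}u(T)\in L^q$, then $u=0$.
\end{theorem}

The plan of the proof is taken from \cite[Section 2]{BDJ}, which builds on
H\"ormander's proof of Beurling's theorem \cite{Ho}. There, a convolution with
a Gaussian makes the function holomorphic and preserves the critical
hypothesis. One then meets a sector of angle $\pi/2$, in which the
Phragm\'en--Lindel\"of principle just fails. It is applied instead to
perturbed functions in slightly smaller sectors, with constants that do not
depend on the perturbation, and polynomial growth follows in the limit.

With a potential we have no entire function of the frequency to work with, so
we carry out this plan in the time variable. The convolution becomes the
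semigroup $e^{-zH}$, and the right angle is the one in \eqref{tau}. The
Phragm\'en--Lindel\"of principle is replaced by logarithmic convexity, in the
manner of Agmon and Nirenberg \cite{AN}. For Gaussian weights, this convexity
is used in \cite{EKPV10} and \cite{EKPV16} along vertical and horizontal lines
of the $\tau$-plane. The new points are that it holds along every curve on
which $\Re(1/\tau)$ is a trigonometrically convex function of $\arg\tau$, and
that deforming such curves continues the solution backwards, down to $\tau=0$.

Section \ref{secprop} collects the estimates for the evolution in complex
time. Theorem \ref{thmain} is proved in Section \ref{secmain}, and Theorems
\ref{thhardy} and \ref{thcp} in Section \ref{secappl}. A standard lemma on
asymptotics is proved in the Appendix.

\section{Properties of the evolution in complex time.}\label{secprop}

For $\Re z\geq0$, the operator $e^{-zH}$ is the sum of the Dyson series
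\begin{equation}\label{dyson}
e^{-zH}=\sum_{j\geq0}(-z)^j\int_{0<t_1<\dots<t_j<1}
e^{(1-t_j)z\Delta}\,V\,e^{(t_j-t_{j-1})z\Delta}\cdots V\,e^{t_1z\Delta}\,dt .
\end{equation}
These operators form a strongly continuous semigroup on the closed half-plane.
On $\Pi_0$ it is holomorphic and maps $L^2$ into the Sobolev space $W^{2,2}$
(see \cite[Chapter IX]{Ka}).

A solution $U$ on $\Pi_\sigma$ therefore satisfies $U'=\Delta U-VU$. Its
derivatives are solutions, and so is any holomorphic extension of $U$ to a
larger half-plane. If $U$ vanishes at one point, it vanishes to the right of
this point, hence everywhere. In particular $e^{-zH}$ is injective.

The first lemma says that the semigroup acts on Gaussian decay as a
convolution with a Gaussian does. Part $(i)$ is the usual weighted energy
estimate, as in \cite{Da}.

\begin{lemma}\label{forward}
Let $z=|z|e^{i\psi}$ with $|\psi|<\pi/2$, and
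$C_z=\exp\bigl(M|z|(\cos\psi)^{-d/2}\bigr)$.
\begin{itemize}
\item[$(i)$] If $b>0$ and $\frac1{b'}=\frac1b+\frac1{a(z)}$, then
$\norm{e^{-zH}g}_{b'}\leq e^{M|z|}\norm g_b$.
\item[$(ii)$] For $g\in L^2$, we have $|e^{-zH}g|\leq C_z\,|G_z|*|g|$.
\item[$(iii)$] The series \eqref{dyson} applied to $\delta_0$ defines a non
zero element $k$ of $\hh_0(V)$, and $|k_z|\leq C_z|G_z|$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $w(t)=\exp(-te^{i\psi}H)g$. Define $b(t)$ by
$1/b(t)=1/b+t/\cos\psi$, and let $\ffi=b(t)\min(|x|,R)^2/4$. Then
$\partial_t\ffi+|\nabla\ffi|^2/\cos\psi\leq0$, so that
\begin{align*}
\frac12\frac{d}{dt}\norm{e^\ffi w}^2
&\leq\int e^{2\ffi}\Bigl((\partial_t\ffi+M)|w|^2-\cos\psi\,|\nabla w|^2
+2|\nabla\ffi||\nabla w||w|\Bigr)dx\\
&\leq M\norm{e^\ffi w}^2 .
\end{align*}
We integrate up to $t=|z|$ and let $R\to\infty$. This gives $(i)$.

Next, $|G_{tz}|=(\cos\psi)^{-d/2}G_{t|z|/\cos\psi}$ for $t>0$. So the
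convolution of $j+1$ such functions, whose parameters $t$ add up to $1$, is
$(\cos\psi)^{-jd/2}|G_z|$. Estimating \eqref{dyson} term by term, we get
$(ii)$ and the inequality $|k_z-G_z|\leq(C_z-1)|G_z|$. Hence $k$ is
holomorphic with values in $L^2$, it is not zero, and
$\norm{k_s}_{1/2s}=O(s^{-d/4})$. The relation $k_{\tau+z}=e^{-zH}k_\tau$
follows from Duhamel's formula for positive $\tau$ and $z$, and then by
analytic continuation.
\end{proof}

For a solution $U$ on $\Pi_\sigma$, let $\Omega(U)$ be the set of pairs
$(\tau,b)\in\Pi_\sigma\times(0,\infty)$ such that, for some $b'>b$, the
function $\norm{U(\cdot)}_{b'}$ is bounded near $\tau$. This set is open, and
a pair stays in it when $b$ is decreased. Near such a point $\tau$, the map
$U$ is holomorphic with values in $L^2_{b'}$. The same is then true of $U'$
and of $\Delta U=U'+VU$. In particular $\Omega(U)\subset\Omega(U')$. An
integration by parts, with truncated weights, also gives
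\begin{equation}\label{grad}
\norm{\nabla g}_b^2\leq2\norm{\Delta g}_b\norm g_b+b^2\norm{\,|x|g}_b^2,
\qquad g\in W^{2,2}.
\end{equation}

We shall differentiate functions of the form
\begin{equation}\label{form}
f(t)=e^{\ffi(\cdot,t)}U(\tau(t)),\qquad t_0\leq t\leq t_1 .
\end{equation}
Here $U\neq0$, the curve $\tau(t)$ is smooth, and $\ffi$ is a quadratic
polynomial in $x$ whose coefficients are smooth in $t$. The quadratic part of
$\Re\ffi$ is $b(t)|x|^2/4$, and \emph{we always assume that
$(\tau(t),b(t))\in\Omega(U)$}. By the above, $f(t)\neq0$, and $f$ is smooth
with values in the space of functions whose derivatives of order at most $2$
are square integrable against every polynomial weight. The Schwartz class is
dense in this space, which justifies the integrations by parts below.

The next lemma is the classical convexity computation of \cite{AN}, in the form
used in \cite{EKPV08}.

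\begin{lemma}\label{convex}
Let $f$ be as in \eqref{form}. Assume that $f'=Sf+Af+F$, where $S(t)$ is
symmetric, $A(t)$ is skew-symmetric, and both are differential operators of
order at most $2$ with polynomial coefficients, smooth in $t$. Assume that
$\norm F\leq h(t)\norm f$, and set
$$
D=\frac{\scal{Sf,f}}{\norm f^2},\qquad Q=\scal{S'f,f}+2\Re\scal{Sf,Af}.
$$
Then
\begin{equation}\label{freq}
\bigl|(\log\norm f)'-D\bigr|\leq h\quad\text{and}\quad
D'\geq\frac{Q}{\norm f^2}-\frac{h^2}2 .
\end{equation}
If moreover $Q\geq-\kappa\norm f^2$ for a constant $\kappa\geq0$, then
$\norm{f(t)}\leq e^{J}\max_{j=0,1}\norm{f(t_j)}$ on $[t_0,t_1]$, where
$$
J=\int_{t_0}^{t_1}\Bigl(2h(t)+\min(t-t_0,t_1-t)
\bigl(\kappa+\tfrac12h(t)^2\bigr)\Bigr)dt .
$$
\end{lemma}

\begin{proof}
We have $(\norm f^2)'=2\scal{Sf,f}+2\Re\scal{F,f}$ and
$\scal{Sf,f}'=Q+2\norm{Sf}^2+2\Re\scal{Sf,F}$. Therefore
$$
\norm f^2D'=Q+2\norm{Sf-Df}^2+2\Re\scal{Sf-Df,F}\geq Q-\tfrac12\norm F^2,
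$$
and \eqref{freq} follows. Let $L$ be the primitive of $D$ which equals
$\log\norm f$ at $t_0$. Then $|L-\log\norm f|\leq\int h$ and
$L''\geq-\kappa-h^2/2$. The last assertion follows, since the Green function
of $-d^2/dt^2$ on $[t_0,t_1]$ with pole $t$ is at most $\min(t-t_0,t_1-t)$.
\end{proof}

As a first application, Gaussian decay on a disc improves inside the disc. The
idea of moving the centre of the weight and averaging comes from
\cite{EKPV10}.

\begin{lemma}\label{gain}
Let $0<b_0<b_1$ and $\delta>0$. There exists $\eps>0$ with the following
property. If $U$ is a solution, $b\in[b_0,b_1]$, and $(\tau,b)\in\Omega(U)$
for $|\tau-\tau_0|<2\delta$, then $(\tau,b+\eps)\in\Omega(U)$ for
$|\tau-\tau_0|<\delta$.
\end{lemma}

\begin{proof}
We may assume that $U\neq0$. Fix $\tau$ with $|\tau-\tau_0|<\delta$, and
$\xi\in\R^d$. For $|t|\leq\delta$, let
$$
\chi(t)=1-t^2/\delta^2,\qquad \ffi=b|x|^2/4+\chi(t)\,\xi\cdot x,\qquad
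f=e^\ffi U(\tau+it).
$$
Lemma \ref{convex} applies with $h=M$ and
$$
S=\partial_t\ffi-i(2\nabla\ffi\cdot\nabla+\Delta\ffi),\qquad
A=i(\Delta+|\nabla\ffi|^2).
$$
Since $S'+[S,A]=-2b\Delta+2b|\nabla\ffi|^2-4i\chi'\xi\cdot\nabla
+\chi''\xi\cdot x$, we have
$$
Q\geq2b\norm{\nabla f}^2-4|\chi'||\xi|\norm{\nabla f}\norm f
+\int\bigl(2b|\nabla\ffi|^2+\chi''\,\xi\cdot x\bigr)|f|^2dx .
$$
We substitute $x=\frac2b(\nabla\ffi-\chi\xi)$ and complete the squares. This
gives $Q\geq-C|\xi|^2\norm f^2$, and so
$$
\norm{e^{\xi\cdot x}U(\tau)}_b\leq
Ce^{C|\xi|^2}\max_\pm\norm{U(\tau\pm i\delta)}_b,
$$
where $C$ depends only on $b_0,b_1,\delta$ and $M$. Let us square this
inequality, multiply by $e^{-(2C+1)|\xi|^2}$ and integrate in $\xi$. With
$\eps=1/(2C+1)$, we find that $\norm{U(\tau)}_{b+2\eps}$ is at most a constant
times $\max_\pm\norm{U(\tau\pm i\delta)}_b$. The latter is locally bounded in
$\tau$.
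\end{proof}

The last lemma singles out the curves that we shall use.

\begin{lemma}\label{curves}
Let $\zeta(t)$ be a smooth curve in $\Pi_0$, let $c\in\C$, and assume that
$f(t)=e^{|x|^2/4\zeta(t)}U(\zeta(t)-c)$ is as in \eqref{form}. In each of the
following cases, Lemma \ref{convex} applies with $h=M|\zeta'|$.
\begin{itemize}
\item[$(i)$] If $\zeta(t)=\rho(t)e^{it}$ with $\rho>0$, and $y(t)=a(\zeta(t))$,
then
$$
Q=\rho^2\,(y''+4y)\,\norm{\nabla f}^2 .
$$
\item[$(ii)$] If $\zeta(t)=te^{i\psi}$ with $t>0$, then $S=\cos\psi\,\Delta$
and $Q=-\frac2t\scal{Sf,f}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Lambda=x\cdot\nabla+d/2$. This operator is skew-symmetric, and
$\Re\scal{\Delta f,\Lambda f}=-\norm{\nabla f}^2$ because
$\nabla\Lambda=(\Lambda+1)\nabla$. The equation $U'=\Delta U-VU$ becomes
$$
f'=\zeta'\Delta f-\frac{\zeta'}{\zeta}\Lambda f-\zeta'Vf .
$$
Write $\zeta'=p+iq$ and $\zeta'/\zeta=\mu+i\vartheta$. Then $\vartheta=1$ in
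case $(i)$ and $\vartheta=0$ in case $(ii)$. We take
$S=p\Delta-i\vartheta\Lambda$ and $A=iq\Delta-\mu\Lambda$, and obtain
$$
Q=\bigl(2(p\mu+q\vartheta)-p'\bigr)\norm{\nabla f}^2 .
$$
In case $(ii)$, we have $p=\cos\psi$ and $\mu=1/t$, which gives the result. In
case $(i)$, we have $\mu=\rho'/\rho$ and
$$
p\mu+q=(\mu^2+1)\rho\cos t,\qquad
p'=(\mu'+\mu^2-1)\rho\cos t-2\mu\rho\sin t .
$$
So the coefficient of $\norm{\nabla f}^2$ is
$\rho\bigl((\mu^2-\mu'+3)\cos t+2\mu\sin t\bigr)$. Differentiating
$y=\rho^{-1}\cos t$ twice shows that it equals $\rho^2(y''+4y)$.
\end{proof}

\section{Generalization of Hardy's theorem at the endpoint.}\label{secmain}

Theorem \ref{thmain} will follow from two propositions. Let us call a solution
$U$ on $\Pi_0$ \emph{tempered} if $\norm{U(s)}_{1/2s}=O(s^{-L})$ as $s\to0^+$,
for some $L$. The first proposition, which is the easier one, describes the
tempered solutions. Constants may now depend on $U$ and on the fixed
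parameters, and $X\asymp Y$ means that $X/Y$ stays between two positive
constants.

\begin{proposition}\label{prop1}
Let $U\neq0$ be a tempered solution. There exists an integer $m\geq0$, called
the degree of $U$, such that:
\begin{itemize}
\item[$(i)$] $\norm{U(s)}\asymp\norm{U(s)}_{1/2s}\asymp s^{-\frac m2-\frac d4}$
as $s\to0^+$;
\item[$(ii)$] for each $\tau\in\Pi_0$,
$\norm{U(\tau)}_{a(\tau)-\eps}\asymp\eps^{-\frac m2-\frac d4}$ as
$\eps\to0^+$;
\item[$(iii)$] for each $\tau\in\Pi_0$ and $N\geq0$, the function
$(1+|x|)^{-N}U(\tau)$ belongs to $L^2_{a(\tau)}$ if and only if
$N>m+\frac d2$.
\end{itemize}
Moreover $\dim\hh_m(V)=\binom{m+d}{d}$ for every $m\geq0$.
\end{proposition}

\begin{proof}
We use the self-similar variables, as in \cite{Po}:
$$
W(r)(y)=s^{d/2}e^{|y|^2/8}\,U(s)(\sqrt s\,y),\qquad s=e^r .
$$
Then $\norm{U(s)}_{1/2s}=s^{-d/4}\norm{W(r)}$ and
$\norm{U(s)}=s^{-d/4}\|e^{-|y|^2/8}W(r)\|$. Duhamel's formula for $U$ says that
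$W$ is a mild solution of
\begin{equation}\label{selfsim}
W'=-\LL W+B(r)W,\qquad \LL=-\Delta+\frac{|y|^2}{16}-\frac d4 ,
\end{equation}
where $B(r)$ is the multiplication by $-e^rV(e^{r/2}y)$. Conversely, a mild
solution of \eqref{selfsim} on $\R$ defines $U(s)$ for $s>0$, and then a
solution on $\Pi_0$ by $U(\tau)=e^{-(\tau-s)H}U(s)$.

The eigenvalues of $\LL$ are the numbers $j/2$, $j\geq0$. The dimension of the
eigenspace $E_j$ is the number of monomials of degree $j$. By Lemma
\ref{asympt} of the Appendix, there exist $m\geq0$ and a non zero $w\in E_m$
such that $e^{mr/2}W(r)\to w$ as $r\to-\infty$. This proves $(i)$. The same
lemma gives $\dim\hh_m(V)=\sum_{j\leq m}\dim E_j=\binom{m+d}d$.

Let us prove $(ii)$, and write $\lambda=\frac m2+\frac d4$. For small $s$,
Lemma \ref{forward} gives $\norm{U(\tau)}_{b}\leq Cs^{-\lambda}$, where
$1/b=2s+1/a(\tau-s)$. Since $b\geq a(\tau)-Cs$, the upper bound follows.

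For the lower bound, we first apply Lemma \ref{forward} from the time $s/2$.
We get
\begin{equation}\label{disc}
\norm{U(\tau')}_{1/4s}\leq Cs^{-\lambda}\qquad\text{for }|\tau'-s|\leq s/4 .
\end{equation}
Cauchy's inequality and the equation give
$\norm{\Delta U(s)}_{1/4s}\leq Cs^{-\lambda-1}$. So, by \eqref{grad},
\begin{equation}\label{disc2}
\norm{\nabla U(s)}_{1/8s}+s^{-1}\norm{\,|x|U(s)}_{1/8s}
\leq Cs^{-\lambda-\frac12}.
\end{equation}
Write $\tau-s=Re^{i\psi}$, and let $K\geq8$ be a constant to be chosen. For
$t_0=Ks\leq t\leq t_1=Ks+R$, set
$$
\zeta(t)=te^{i\psi},\qquad
f(t)=e^{|x|^2/4\zeta(t)}\,U\bigl(s+(t-t_0)e^{i\psi}\bigr).
$$
Since $4s+(t-t_0)/\cos\psi<t/\cos\psi=1/a(\zeta(t))$, it follows from
\eqref{disc} and Lemma \ref{forward} that $f$ is as in \eqref{form}. By $(i)$,
$\norm{f(t_0)}\geq\norm{U(s)}\geq cs^{-\lambda}$. By \eqref{disc2}, it follows
that
$$
D(t_0)=-\cos\psi\,\frac{\norm{\nabla f(t_0)}^2}{\norm{f(t_0)}^2}
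\geq-\frac Cs .
$$
Lemma \ref{curves} $(ii)$ and \eqref{freq} give $(t^2D)'\geq-M^2t^2/2$. Hence
$$
D(t)\geq-\frac{CK^2s}{t^2}-\frac{M^2t}{6}.
$$
The integral of the right hand side over $[t_0,t_1]$ stays bounded as
$s\to0$. By \eqref{freq} again, $\norm{f(t_1)}\geq cs^{-\lambda}$. But
$\norm{f(t_1)}=\norm{U(\tau)}_b$, where
$$
\frac1b=\frac{Ks}{\cos\psi}+\frac1{a(\tau-s)}\geq\frac1{a(\tau)}+s
$$
once $K$ is large enough in terms of $\tau$. Then $b\leq a(\tau)-cs$, and the
lower bound follows.

Finally, for $N>0$ and $\eps_0$ small, we have
$(1+|x|)^{-2N}\asymp\int_0^{\eps_0}\eps^{N-1}e^{-\eps|x|^2/2}d\eps$. By $(ii)$,
the condition in $(iii)$ is then equivalent to the convergence of
$\int_0^{\eps_0}\eps^{N-1-m-d/2}d\eps$. For $N=0$ it fails, again by $(ii)$.
\end{proof}

The main point is the converse: critical decay at two times comes only from
tempered solutions.

\begin{proposition}\label{prop2}
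Let $\alpha\beta=4T$ and $N\geq0$, and let $u$ be a solution of \eqref{schr}
which satisfies \eqref{hyp}. Then $u(t)=U(\tau_1+it)$, where $U$ is a solution
on $\Pi_0$ and
$$
\norm{U(s)}_{1/2s}=O(s^{-N})\qquad\text{as }s\to0^+ .
$$
\end{proposition}

\begin{proof}
For $\Re\tau\geq\Re\tau_1$, define $U(\tau)=e^{-(\tau-\tau_1)H}u(0)$, so that
$U(\tau_1+it)=u(t)$. Let $\Pi_{\sigma_0}$, with
$-\infty\leq\sigma_0\leq\Re\tau_1$, be the largest half-plane to which $U$
extends holomorphically. We keep the name $U$ for the extension, and write
$\Omega=\Omega(U)$.

\step{First}{Let $\omega_j=2\tau_j$, $j=1,2$. Then $(\omega_j,b)\in\Omega$ for
$0<b<a(\omega_j)$, and, for small $\eps>0$,
\begin{equation}\label{ends}
\norm{U(\omega_j)}_{a(\omega_j)-\eps}\leq C\eps^{-N/2}.
\end{equation}
Moreover, there exists $b_*>0$ such that $(\tau,b_*)\in\Omega$ for all $\tau$
in a neighborhood of the segment $[\omega_1,\omega_2]$.}

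By \eqref{hyp}, $\norm{U(\tau_j)}_{a(\tau_j)-\eps}\leq C\eps^{-N/2}$. For
$\Re\tau>\Re\tau_j$, Lemma \ref{forward} then gives
$$
\norm{U(\tau)}_{b}\leq Ce^{M|\tau-\tau_j|}\eps^{-N/2},\qquad
\frac1b=\frac1{a(\tau_j)-\eps}+\frac1{a(\tau-\tau_j)} .
$$
This number $b$ is positive and continuous in $\tau$. At $\tau=\omega_j$ it is
at least $\frac12a(\tau_j)-\eps=a(\omega_j)-\eps$. The three assertions
follow.\hfill$\diamond$

\medskip
We now move the origin a little, so that $[\omega_1,\omega_2]$ is seen under
an angle smaller than $\pi/2$. Let
$$
\theta_0=\arg\tau_1+\frac\pi4=\arg\tau_2-\frac\pi4\in
\Bigl(-\frac\pi4,\frac\pi4\Bigr),\qquad \nu=e^{2i\theta_0}.
$$
For $\eta>0$, set
$$
\zeta_j=\omega_j+\eta\nu,\qquad\theta_j=\arg\zeta_j,\qquad
\ell=\eta\,\frac{2T+\eta}{T+\eta}.
$$
Since $\Re\nu>0$ and $\zeta_2-\zeta_1=2iT$, we have
$-\pi/2<\theta_1<\theta_2<\pi/2$.

\step{Second}{For every $\eta>0$, we have $|\theta_j-\theta_0|<\pi/4$ and
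\begin{equation}\label{loss}
a(\zeta_j)=a(\omega_j)\Bigl(1-\frac{\eta^2}{|\zeta_j|^2}\Bigr).
\end{equation}
The arc
$$
\zeta(\theta)=\frac{\ell\cos\theta}{\cos2(\theta-\theta_0)}\,e^{i\theta},
\qquad\theta_1\leq\theta\leq\theta_2,
$$
joins $\zeta_1$ to $\zeta_2$, and on it
$a(\zeta(\theta))=\ell^{-1}\cos2(\theta-\theta_0)$.}

By the choice of $\nu$, we have $\nu\overline{\omega_1}=i\omega_1$ and
$\nu\overline{\omega_2}=-i\omega_2$. Hence
$$
a(\omega_j)-a(\zeta_j)=\frac{\eta}{|\zeta_j|^2}
\Re\frac{\nu\overline{\omega_j}+\eta}{\omega_j}
=\frac{\eta^2a(\omega_j)}{|\zeta_j|^2},
$$
which is \eqref{loss}. From \eqref{tau} we also get
$\Re(\nu/\omega_j)=1/2T$ for both values of $j$. Thus
$|\zeta_j|^2=|\omega_j|^2(1+\eta/T)+\eta^2$, and \eqref{loss} reads
$a(\zeta_j)=(1+\eta/T)\Re\omega_j/|\zeta_j|^2$. Since
$\nu\overline{\omega_j}^{\,2}$ is purely imaginary,
\begin{equation}\label{cosend}
\cos2(\theta_j-\theta_0)=\Re\frac{\nu\overline{\omega_j}+\eta}{\zeta_j}
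=\frac{\eta\Re\omega_j}{|\zeta_j|^2}+\eta\,a(\zeta_j)=\ell\,a(\zeta_j).
\end{equation}
This is positive for all $\eta>0$, and $\theta_j-\theta_0\to\theta_0$ as
$\eta\to\infty$. By continuity, $|\theta_j-\theta_0|<\pi/4$, so the arc is
well defined. The formula for $a(\zeta(\theta))$ is immediate. A point of
$\Pi_0$ is determined by its argument and by the value of $a$, so
\eqref{cosend} gives $\zeta(\theta_j)=\zeta_j$.\hfill$\diamond$

\medskip
We attach to this arc the compact set
$$
\Gamma_\eta=\bigl\{\bigl(\zeta(\theta)-\eta\nu,\ a(\zeta(\theta))\bigr):\
\theta_1\leq\theta\leq\theta_2\bigr\}\subset\C\times(0,\infty).
$$
It depends continuously on $\eta$, and its ends are the pairs
$(\omega_j,a(\zeta_j))$.

\step{Third}{Let $Y$ be any solution such that $\Gamma_\eta\subset\Omega(Y)$.
Then
\begin{equation}\label{maxp}
\norm{Y(\tau)}_b\leq C_\eta\max_{j=1,2}\norm{Y(\omega_j)}_{a(\zeta_j)}
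\qquad\text{for all }(\tau,b)\in\Gamma_\eta .
\end{equation}
The constant $C_\eta$ does not depend on $Y$, and is bounded for
$0<\eta\leq1$.}

Assume that $Y\neq0$, and let
$f(\theta)=e^{|x|^2/4\zeta(\theta)}Y(\zeta(\theta)-\eta\nu)$. The function
$y(\theta)=a(\zeta(\theta))$ satisfies $y''+4y=0$. So $Q=0$ by Lemma
\ref{curves} $(i)$, and Lemma \ref{convex} gives \eqref{maxp} with
$C_\eta=e^J$, $\kappa=0$ and $h=M|\zeta'|$.

It remains to bound $J$ for $\eta\leq1$. Let
$v(\theta)=\frac\pi4-|\theta-\theta_0|$. Then
$\cos2(\theta-\theta_0)\asymp v$, and $v\geq c\eta$ on $[\theta_1,\theta_2]$
by \eqref{cosend}. Moreover $|\zeta'|\leq C\eta/v^2$ and
$\min(\theta-\theta_1,\theta_2-\theta)\leq v$. Consequently
$$
J\leq C\int_{c\eta}^\infty\Bigl(\frac{M\eta}{v^2}+\frac{M^2\eta^2}{v^3}\Bigr)dv
\leq C(M+M^2),
$$
which does not depend on $\eta$.\hfill$\diamond$

\step{Fourth}{We have $\Gamma_\eta\subset\Omega$ for every $\eta>0$.}

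Let $I$ be the set of $\eta>0$ for which this holds. It is open, because
$\Omega$ is open and $\Gamma_\eta$ is compact.

It contains all large $\eta$. Indeed, as $\eta\to\infty$, we have
$\theta_j=2\theta_0+O(1/\eta)$ and $\zeta''(\theta)=O(\eta)$ on
$[\theta_1,\theta_2]$. So the arc $\zeta(\theta)-\eta\nu$ is at distance
$O(1/\eta)$ from its chord $[\omega_1,\omega_2]$, while
$a(\zeta(\theta))\leq1/\ell$ tends to $0$. The last assertion of the first step
applies.

We show that $I$ is closed in $(0,\infty)$, as in the continuity principle of
several complex variables. Let $\eta_k\in I$ tend to $\eta>0$. By \eqref{loss}
and the first step, there exist $\delta>0$ and numbers
$c_j>a(\omega_j+\eta\nu)$ such that $\norm{U(\cdot)}_{c_j}$ is bounded near the
disc $|\tau-\omega_j|\leq2\delta$. Cauchy's inequalities give
$$
\|U^{(n)}(\omega_j)\|_{c_j}\leq C\,n!\,(2\delta)^{-n},\qquad n\geq0 .
$$
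Take $k$ so large that $a(\omega_j+\eta_k\nu)<c_j$. Since $V$ does not depend
on time, $U^{(n)}$ is a solution, and
$\Gamma_{\eta_k}\subset\Omega\subset\Omega(U^{(n)})$. So \eqref{maxp} applies
to it, and
$$
\|U^{(n)}(\tau)\|_b\leq C\,C_{\eta_k}\,n!\,(2\delta)^{-n}\qquad
\text{for }(\tau,b)\in\Gamma_{\eta_k},\ n\geq0 .
$$

Fix such a pair $(\tau,b)$. The Taylor series of $U$ at $\tau$ converges in
$L^2_b$ on the disc of radius $2\delta$. As
$U^{(n)}(\tau+it)=e^{-itH}U^{(n)}(\tau)$, the Taylor series at each point
$\tau+it$, $t\in\R$, converges in $L^2$ on a disc of the same radius. Hence
$\sigma_0\leq\Re\tau-2\delta$, and $(\tau',b')\in\Omega$ whenever
$|\tau'-\tau|<2\delta$ and $0<b'<b$. The numbers $b$ that occur stay in a
compact subset of $(0,\infty)$. So Lemma \ref{gain} provides $\eps>0$,
independent of $k$ and of the pair, such that
$$
(\tau',b')\in\Omega\qquad\text{whenever }|\tau'-\tau|<\delta
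\text{ and }0<b'<b+\eps .
$$
Every point of $\Gamma_\eta$ is a limit of points of $\Gamma_{\eta_k}$, so
$\eta\in I$. We conclude that $I=(0,\infty)$.\hfill$\diamond$

\step{Fifth}{We let $\eta$ tend to $0$.}

For small $\eta$ we have $\theta_1<\theta_0<\theta_2$. Since
$\zeta(\theta_0)=\ell(1+\nu)/2$ and $\ell=2\eta+O(\eta^2)$, the corresponding
point of $\Gamma_\eta$ is $(\tau_\eta,1/\ell)$ with
$$
\tau_\eta=\zeta(\theta_0)-\eta\nu=\eta+O(\eta^2).
$$
It belongs to $\Omega$, so $\sigma_0\leq0$ and $U$ is a solution on $\Pi_0$. By
\eqref{loss}, $a(\zeta_j)\leq a(\omega_j)-c\eta^2$. Then \eqref{ends} and
\eqref{maxp} give $\norm{U(\tau_\eta)}_{1/\ell}\leq C\eta^{-N}$.

We finally apply Lemma \ref{forward} with $z=2\eta-\tau_\eta$. As
$\ell+1/a(z)=3\eta+O(\eta^2)\leq4\eta$, we obtain
$\norm{U(2\eta)}_{1/4\eta}\leq C\eta^{-N}$. This is the required estimate, with
$s=2\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmain}]
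Let $u\neq0$ satisfy \eqref{hyp}. By Proposition \ref{prop2},
$u(t)=U(\tau_1+it)$ with $U$ tempered. Let $m$ be its degree. Then
$U\in\hh_m(V)$, and Proposition \ref{prop1} $(iii)$ at $\tau=\tau_1$ gives
$m<N-d/2$. Conversely, a non zero element of $\hh_m(V)$ has degree at most
$m$. If $m<N-d/2$, the same statement at $\tau_1$ and $\tau_2$ gives
\eqref{hyp}. The dimension was computed in Proposition \ref{prop1}.
\end{proof}

Theorem \ref{thend} alone does not need Proposition \ref{prop1}. Indeed, for
$N=0$, Proposition \ref{prop2} says that $e^{|x|^2/8s}U(s)$ stays bounded in
$L^2$ as $s\to0$. So $U(s)$ tends weakly to $0$, and
$u(0)=e^{-(\tau_1-s)H}U(s)$ must vanish. The proof also shows why the examples
of \cite{EKPV10} and \cite{FS} escape it. We use the equation, with the same
bound on $V$, at complex times as close to $\tau=0$ as we like, and we use it
for all time derivatives of the solution.

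\section{Applications to other uncertainty principles.}\label{secappl}

\begin{proof}[Proof of Theorem \ref{thhardy}]
If $\alpha\beta<4T$, then \eqref{hardy} holds for slightly larger values of
$\alpha$ and $\beta$, and Theorem \ref{thend} applies.

If $\alpha\beta=4T$, then \eqref{hyp} holds with $N=(d+1)/2$. By Theorem
\ref{thmain}, $u(t)=U(\tau_1+it)$ with $U\in\hh_0(V)$. This space has
dimension $1$. By Lemma \ref{forward} $(iii)$, it is spanned by $k$, and
$k_{\tau_1}$, $k_{\tau_2}$ satisfy the required pointwise bounds.

If $\alpha\beta>4T$, choose $\alpha'<\alpha$ and $\beta'<\beta$ with
$\alpha'\beta'=4T$, and let $\tau_1',\tau_2'$ be the corresponding points
\eqref{tau}. Take $u(0)=e^{-\tau_1'H}g$, where $g\in L^2$ has compact support.
Then $u(T)=e^{-\tau_2'H}g$, and Lemma \ref{forward} $(ii)$ gives both bounds.
The adjoint of $e^{-\tau_1'H}$ is an operator of the same kind, with potential
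$\overline V$. It is therefore injective, and these data are dense.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thcp}]
Let $U(\tau)=e^{-(\tau-\tau_1)H}u(0)$ and $a_j=a(\tau_j)$. Write
$|U(\tau_j)|=e^{-a_j|x|^2/4}g_j$, with $g_1\in L^p$ and $g_2\in L^q$. By Lemma
\ref{forward} $(ii)$ with $z=\tau_j$,
$$
e^{a_j|x|^2/8}\,|U(2\tau_j)(x)|\leq C\int e^{-a_j|y-x/2|^2/2}g_j(y)\,dy .
$$
The right hand side is bounded for $j=1,2$. So Proposition \ref{prop2} applies
to $t\mapsto U(2\tau_1+it)$, with parameters $2T$, $\sqrt2\alpha$,
$\sqrt2\beta$ and $N=d$. It shows that $U$ extends to a tempered solution.

For one value of $j$, the right hand side also belongs to $L^r$ for some
$2\leq r<\infty$. H\"older's inequality then gives
$(1+|x|)^{-d/2}U(2\tau_j)\in L^2_{a(2\tau_j)}$. By Proposition \ref{prop1}
$(iii)$, this is impossible unless $U=0$.
\end{proof}

\section*{Appendix}
\setcounter{lemma}{0}
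\renewcommand{\thelemma}{A.\arabic{lemma}}

We prove here the facts on \eqref{selfsim} that were used in Proposition
\ref{prop1}. The argument is the usual one for a small perturbation of an
equation with spectral gaps. It only uses the spectrum of $\LL$ and the bound
$\norm{B(r)}\leq Me^r$. For an integer $m\geq-1$, let $X_m$ be the space of
mild solutions $W\in C(\R;L^2)$ of \eqref{selfsim} such that
$\norm{W(r)}=O(e^{-(\frac m2+\frac14)r})$ as $r\to-\infty$.

\begin{lemma}\label{asympt}
We have $X_{-1}=\{0\}$. For $m\geq0$, every $W\in X_m$ satisfies
$$
e^{mr/2}W(r)=w+O(e^{r/2})\qquad\text{as }r\to-\infty
$$
for some $w\in E_m$. The map $W\mapsto w$ is onto $E_m$, and its kernel is
$X_{m-1}$.
\end{lemma}

In particular $X_m$ corresponds to $\hh_m(V)$. For a non zero tempered
solution, the least $m$ such that $W\in X_m$ gives $w\neq0$.

\begin{proof}
Since $\LL\geq0$, Gronwall's lemma gives $\norm{W(r)}\leq\exp(Me^r)\norm{W(r')}$
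for $r'<r$. Letting $r'\to-\infty$, we get $X_{-1}=\{0\}$.

Let $W\in X_m$ with $m\geq0$. Then $B(r)W(r)=O(e^{(\frac34-\frac m2)r})$. Call
$P_j$ the orthogonal projection onto $E_j$, and $P_+=\sum_{j>m}P_j$. As
$\LL\geq(m+1)/2$ on the range of $P_+$, we may send the initial time to
$-\infty$ in Duhamel's formula, and
$$
P_+W(r)=\int_{-\infty}^re^{-(r-r')\LL}P_+B(r')W(r')\,dr'
=O\bigl(e^{(\frac34-\frac m2)r}\bigr).
$$
For $j\leq m$, the derivative of $e^{jr/2}P_jW$ is
$O(e^{(\frac34+\frac{j-m}2)r})$. For $j=m$, this gives
$e^{mr/2}P_mW=w+O(e^{3r/4})$. For $j<m$, we integrate from $r$ to $0$ and get
$e^{mr/2}P_jW=O(e^{r/2})$. The expansion follows, and it shows that the kernel
is $X_{m-1}$.

Now let $w\in E_m$, and put $P_-=\sum_{j<m}P_j$ and
$\lambda=\frac m2-\frac14$. Define
$$
\mathcal G(r)=e^{-r\LL}(I-P_-)\quad\text{for }r>0,\qquad
\mathcal G(r)=-e^{-r\LL}P_-\quad\text{for }r<0 .
$$
Then $\norm{\mathcal G(r)}\leq e^{-\lambda r-|r|/4}$. If $8Me^{r_0}<1$, the map
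$$
Z\longmapsto\int_{-\infty}^{r_0}\mathcal G(r-r')B(r')
\bigl(e^{-mr'/2}w+Z(r')\bigr)dr'
$$
is a contraction for the norm $\sup_{r\leq r_0}e^{\lambda r}\norm{Z(r)}$. Let
$Z$ be its fixed point. Then $W=e^{-mr/2}w+Z$ solves \eqref{selfsim} for
$r\leq r_0$, and $e^{mr/2}W(r)\to w$. We extend it to $r>r_0$ by solving the
equation forwards.
\end{proof}

\end{document}
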